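\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=2.5cm,right=2.5cm,bottom=2.75cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\I}{\mathbb I}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
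\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Ch}{\mathscr C}
\newcommand{\bP}{\mathbf P}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[Irreducible representations of twisted Yangians]{Finite-dimensional irreducible representations of twisted Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite-dimensional irreducible representations of the twisted Yangian of an arbitrary symmetric pair $(\g,\fk)$ with $\g$ simple. This covers the iYangians of all quasi-split types, the pairs BDI and CII, and all exceptional pairs. The irreducible modules are labelled by Drinfeld polynomials with a reflection symmetry, a character of the fundamental group of the symmetric subgroup, and a Borel subalgebra stable under the involution, modulo explicit elementary moves. The main tool is a formula for the change of a highest weight under the reflection in a noncompact simple root. We derive it from the coideal property, without using a presentation.
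\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Drinfeld \cite{Dr87} showed that the finite-dimensional irreducible modules over the Yangian $Y(\g)$ correspond to tuples of monic polynomials, one for each node of the Dynkin diagram. For twisted Yangians the same problem has been attacked one family at a time, through $R$-matrix presentations. Molev \cite{Mol98} solved it for Olshanski's algebras \cite{Ols92} of types AI and AII, and Molev and Ragoucy \cite{MR02} solved it in type AIII. Guay, Regelskis and Wendlandt \cite{GRW17,GRW19} treated the types CI and DIII, the trivial involution in types BCD, and the pairs $(\fso_N,\fso_{N-2}\oplus\fso_2)$ and $(\fso_{2n+1},\fso_{2n})$. For general pairs of types BDI and CII they found necessary conditions. We know of no earlier classification for these pairs, or for an exceptional Lie algebra.

In their work on affine Grassmannian islices, Lu, Wang and Weekes \cite{LWW25} characterize twisted Yangians by axioms that make sense for every symmetric pair. They point to the representation theory of the iYangians and their shifted versions as a subject to be developed. In this paper we classify the finite-dimensional irreducible modules over every algebra satisfying their axioms.

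\subsection{Twisted Yangians and their highest weights}\label{ssec:intro1}

Let $\theta$ be an automorphism of a complex simple Lie algebra $\g$ with $\theta^2=\id$, and let $\g=\fk\oplus\fp$ be the eigenspace decomposition. A twisted Yangian is a left coideal subalgebra $\B\subset Y(\g)$ with $\gr\B=U(\g[z]^\theta)$, where $\theta(xz^r)=\theta(x)(-z)^r$. It determines a central element $\zeta$ of $\fk$ (Lemma \ref{lem:degone}), which vanishes when $\fk$ is semisimple. We leave aside the pair $(\fsl_{2n+1},\fso_{2n+1})$. For this pair Lemma \ref{lem:degone} identifies $\B$ with Olshanski's special twisted Yangian, and the classification is Molev's.

Fix a Borel subalgebra $\fb_\fk$ of $\fk$. Let $\Ch$ be the finite set of $\theta$-stable Borel subalgebras of $\g$ containing $\fb_\fk$; we call them \emph{chambers}. For $\fb\in\Ch$, the involution permutes the simple roots $\alpha_i$, $i\in\I$, by a diagram automorphism $\tau$. A node $i$ is \emph{complex} if $\tau i\ne i$. Otherwise it is \emph{compact} or \emph{noncompact}, according as its root space lies in $\fk$ or in $\fp$. Reflection at a noncompact node gives another chamber $s_i\fb$.

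Put $d_i=(\alpha_i,\alpha_i)/2$, and let $\rho_\fp$ be half the sum of the weights of $\fb\cap\fp$. Define
\begin{equation}\label{eq:kappa}
\kappa_i=\begin{cases}-(\tfrac12\rho_\fp+\zeta,\alpha_i),& i\text{ noncompact},\\ 0,&\text{otherwise},\end{cases}
\qquad\qquad \ang a=\frac{u+a}{u-a}\quad(a\in\C).
\end{equation}
After a shift of the spectral parameter, a highest weight of $\B$ relative to $\fb$ is a tuple $\La=(\La_i(u))_{i\in\I}$ of series in $1+u^{-1}\C[\![u^{-1}]\!]$ with $\La_i(u)\La_{\tau i}(-u)=1$ (Theorem \ref{thm:hw}). We write $L(\fb,\La)$ for the irreducible module with this highest weight.

\subsection{The classification}\label{ssec:intro2}

An \emph{iDrinfeld polynomial} is a tuple $\bP=(P_i(u))_{i\in\I}$ of monic polynomials such that $P_{\tau i}(u)=\pm P_i(-u)$ for all $i$, and $P_i$ is even when $\tau i=i$.

Let $\Pi$ be the group of $\fk$-integral weights modulo the restrictions of integral weights of $\g$. Thus $\Pi=\operatorname{Hom}(\pi_1(K),\C^\times)$, where $K$ is the fixed subgroup of $\theta$ in the simply connected group of $\g$. It has order $1$ or $2$ if $\fk$ is semisimple, and it is $\C/\Z$ otherwise. Order $\C$ lexicographically by real and imaginary parts, and denote this order by $\preceq$. For $\chi\in\Pi$ and a noncompact node $i$, let $\chi_i$ be the representative of $(\chi,\alpha_i)\in\C/d_i\Z$ with $0\preceq\chi_i\prec d_i$. At the other nodes put $\chi_i=0$. Let $L(\fb,\chi,\bP)$ be the irreducible module with highest weight
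\begin{equation}\label{eq:param}
\La_i(u)=\frac{P_i(u+d_i/2)}{P_i(u-d_i/2)}\cdot\frac{\ang{\kappa_i+\chi_i}}{\ang{\kappa_i}}\qquad(i\in\I).
\end{equation}

\begin{alphatheorem}[Theorem \ref{thm:main}]\label{thm:A}
The finite-dimensional irreducible $\B$-modules are exactly the modules $L(\fb,\chi,\bP)$, where $\fb\in\Ch$, $\chi\in\Pi$, and $\bP$ is an iDrinfeld polynomial. Two triples give isomorphic modules if and only if they are related by a sequence of moves
\begin{equation}\label{eq:move}
(\fb,\chi,\bP)\longleftrightarrow(s_i\fb,\chi,\bP),\qquad i\text{ noncompact},\quad \chi_i=0,\quad P_i(\kappa_i+d_i/2)\neq0 .
\end{equation}
\end{alphatheorem}

For example, the modules in type CII are labelled by an iDrinfeld polynomial and a word in two letters. Two adjacent letters may be exchanged unless the corresponding $P_i$ vanishes at one prescribed point (Example \ref{eg:CII}).

\subsection{Noncompact reflections}

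Drinfeld's proof reduces to rank one at each simple root. For twisted Yangians this is not enough, since the simple roots of $\fk$ need not all be visible among the simple roots of a single chamber. Each of them is visible in some chamber, however, so we need to follow a highest weight from one chamber to the next.

Put $M_i=\La_i\ang{\kappa_i}$. At a noncompact node $i$, finite dimensionality forces
\begin{equation}\label{eq:normal}
M_i(u)=\frac{P(u+d_i/2)}{P(u-d_i/2)}\,\ang{\gamma_i},\qquad P\text{ monic and even},\quad P(\gamma_i+d_i/2)\ne0,
\end{equation}
for a unique pair $(P,\gamma_i)$.

\begin{alphatheorem}[Theorem \ref{thm:reflection}]\label{thm:B}
If \eqref{eq:normal} holds, then $L(\fb,\La)$ is a highest weight module for $s_i\fb$. Its new highest weight is obtained by replacing $\gamma_i$ with $-\gamma_i-d_i$ in $M_i$, and multiplying each other $M_j$ by $\prod_{k=1}^{n}\ang{\gamma_i+(k-n/2)d_i}$, where $n=-(\alpha_i,\alpha_j)/d_i$.
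\end{alphatheorem}

This gives a test, with at most $\frac12\dim\fp$ reflections, for the finite dimensionality of $L(\fb,\La)$ in any fixed chamber (Corollary \ref{cor:test}).

\subsection{Restriction from the Yangian}

The classification shows how much of the representation theory of $\B$ comes from $Y(\g)$.

\begin{alphatheorem}[Corollary \ref{cor:restriction}]\label{thm:C}
A finite-dimensional irreducible $\B$-module is a composition factor of a finite-dimensional $Y(\g)$-module if and only if the action of $\fk$ on it integrates to $K$. If $\fk$ is semisimple, there is a finite list of finite-dimensional $\B$-modules $N$ such that every finite-dimensional irreducible $\B$-module is a composition factor of some $V\otimes N$, with $V$ a finite-dimensional $Y(\g)$-module.
\end{alphatheorem}

\subsection{Related works and perspectives}

Twisted Yangians were constructed by $R$-matrices in the classical types \cite{Ols92,MR02,GR16}, and in terms of Drinfeld's generators $J(x)$ in \cite{Mac02,BR17}. The coideal structure of the iYangians, conjectured in \cite{LWW25}, is the subject of \cite{Lu26a,HL26}. Lu \cite{Lu26b} classifies twisted Yangians as coideal subalgebras. The uniqueness statements in Lemma \ref{lem:degone} and \S\ref{ssec:models} are of that kind; we prove them for completeness and claim no novelty for them.

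Our input from the representation theory of twisted Yangians is Molev's classification in rank one, recalled in \S\ref{ssec:models}. His treatment of $(\fsl_{2n},\fso_{2n})$ uses an outer automorphism of $\fso_{2n}$, and this is the first instance of Theorem \ref{thm:B}. The rule also resembles the odd reflections for super Yangians \cite{Mol22,Lu22}. Reduction to low rank is used throughout \cite{GRW17,GRW19}; our version is the $B$-algebra construction familiar from \cite{BLPW16}. The choice of a chamber through a weight of extremal norm is modelled on Vogan's theory of lowest $K$-types \cite{Vog79}.

We do not compute dimensions or characters. We also do not treat the shifted iYangians of \cite{LWW25}, which in general do not contain $\fk$. Weight modules over their truncations are studied in \cite{SSX26}.

Section \ref{sec:parabolic} sets up parabolic reduction. Section \ref{sec:rankone} identifies the reductions of rank one and determines the highest weights. Theorem \ref{thm:B} is proved in Section \ref{sec:reflections} and Theorem \ref{thm:A} in Section \ref{sec:classification}. Section \ref{sec:examples} contains consequences and examples.

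\section{Twisted Yangians and parabolic reduction}\label{sec:parabolic}

In this section we fix conventions, and we attach to each $\theta$-stable parabolic subalgebra a twisted Yangian of its Levi factor. Throughout, $\N=\{0,1,2,\dots\}$.

\subsection{Yangians}

Fix an invariant form on $\g$ that is positive on the roots, and use it to identify a Cartan subalgebra $\ft$ with $\ft^*$. Let $\Omega\in\g\otimes\g$ be the Casimir tensor. The Yangian $Y=Y(\g)$, taken at $\hbar=1$, is generated by the primitive elements $x\in\g$ and by elements $J(x)$ with
\[
[x,J(y)]=J([x,y]),\qquad \Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac12[x\otimes1,\Omega].
\]
It is filtered by $\deg x=0$ and $\deg J(x)=1$, and $\gr Y=U(\g[z])$ as Hopf algebras. The \emph{symbol} of an element is its leading term in $\gr Y$. The adjoint group acts on $Y$ by Hopf automorphisms, and so do the \emph{shifts} $J(x)\mapsto J(x)+ax$, $a\in\C$. The filtration with $\deg x=1$ and $\deg J(x)=2$ shows that $Y$ is a connected coalgebra.

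A Borel subalgebra $\fb\supset\ft$ determines Drinfeld generators $x_{i,r}^\pm,h_{i,r}$, with $h_{i,0}=\alpha_i$, and a triangular decomposition of $Y$ compatible with the filtration. Put
\[
h_i(u)=1+\sum_{r\geq0}h_{i,r}u^{-r-1},\qquad t_i(u)=\log h_i(u)=\sum_{r\geq0}t_{i,r}u^{-r-1}.
\]
A shift replaces $u$ by $u-a$. Choose root vectors with $(x_\beta^+,x_\beta^-)=1$. We use the following standard formulas; see \cite{GNW18} for the first two and \cite[\S2]{GTL13} for the third:
\begin{align}
J(\alpha_i)&=t_{i,1}+\tfrac14\sum_{\beta>0}(\beta,\alpha_i)(x_\beta^+x_\beta^-+x_\beta^-x_\beta^+),\label{eq:Jh}\\
\Delta t_{i,1}&=t_{i,1}\otimes1+1\otimes t_{i,1}-\sum_{\beta>0}(\beta,\alpha_i)\,x_\beta^-\otimes x_\beta^+,\label{eq:Dt}\\
[t_j(u),x_{i,s}^\pm]&=\pm\frac{2\sinh\big((\alpha_i,\alpha_j)\partial_u/2\big)}{\partial_u}\sum_{r\geq0}x^\pm_{i,r+s}u^{-r-1}.\label{eq:tx}
\end{align}
Moreover $\Delta h_i(u)\equiv h_i(u)\otimes h_i(u)$ modulo terms whose second factor has positive weight \cite{CP94}.

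Let $V(h)$ be the irreducible highest weight $Y$-module with highest weight $h=(h_i(u))$. It is finite-dimensional if and only if $h_i(u)=Q_i(u+d_i/2)/Q_i(u-d_i/2)$ for monic polynomials $Q_i$ \cite{Dr87}. Its weight spaces are finite-dimensional whenever all $h_i(u)$ are rational \cite[\S3]{HZ24}.

\subsection{Twisted Yangians}

The following is the definition of \cite[\S3.4]{LWW25}, specialized at $\hbar=1$.

\begin{dfn}
A \emph{twisted Yangian} for $(\g,\theta)$ is a subalgebra $\B\subset Y$ such that $\Delta\B\subset Y\otimes\B$ and $\gr\B=U(\g[z]^\theta)$.
\end{dfn}

In particular $\B\cap U(\g)=U(\fk)$. We use the same definition for semisimple Lie algebras.

\begin{lem}\label{lem:coinv}
Let $H$ be a filtered bialgebra with $\gr H=U(\mathfrak a)$, and let $C\subset H$ be a left coideal subalgebra. Then $\gr C=U(\mathfrak c)$ for a graded Lie subalgebra $\mathfrak c\subset\mathfrak a$. If $b\notin C$ and $\Delta b\in1\otimes b+H\otimes C$, then $b+C$ contains an element whose symbol lies in $\mathfrak a\setminus\mathfrak c$.
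\end{lem}

\begin{proof}
By cocommutativity $\gr C$ is a subbialgebra of $U(\mathfrak a)$, so it is an enveloping algebra. Symmetrization identifies the coalgebras $U(\mathfrak c)\subset U(\mathfrak a)$ with $S(\mathfrak c)\subset S(\mathfrak a)$. Choose $b$ of least degree in its coset. Its symbol is not in $S(\mathfrak c)$, but all its first partial derivatives are. Hence the symbol lies in $S(\mathfrak c)+\mathfrak a$, and we subtract an element of $C$.
\end{proof}

Let $C_\fk$ and $\Omega_\fk$ be the Casimir element and the Casimir tensor of $\fk$.

\begin{lem}\label{lem:degone}
Let $\theta\neq\id$. There are a unique scalar $c_0$ and a unique central element $\zeta\in\fk$ such that
\begin{equation}\label{eq:By}
J(y)+\tfrac14[y,C_\fk]+c_0y+[\zeta,y]\in\B\qquad\text{for all }y\in\fp .
\end{equation}
The same holds for $\fsl_2\oplus\fsl_2$ with $\theta$ exchanging the summands.
\end{lem}

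\begin{proof}
The element $B(y)=J(y)+\frac14[y,C_\fk]$ satisfies
\begin{equation}\label{eq:DB}
\Delta B(y)=B(y)\otimes1+1\otimes B(y)+[y\otimes1,\Omega_\fk].
\end{equation}
Let $b\in\B$ have symbol $yz$. Then $a=b-B(y)$ lies in $U(\g)$, and $\Delta a-1\otimes a\in U(\g)\otimes U(\fk)$. By Lemma \ref{lem:coinv}, $a\in U(\fk)+\fp$. So there is a unique $\varphi(y)\in\fp$ with $B(y)+\varphi(y)\in\B$, and $\varphi$ is $\fk$-linear. If $\fk$ is semisimple, then $\fp$ is irreducible. Otherwise $\fp$ is the sum of two irreducible modules, on which the center of $\fk$ acts by opposite nonzero characters. Schur's lemma gives the stated form of $\varphi$.
\end{proof}

For $\theta=\id$ we put $\zeta=0$. A shift changes $c_0$ by an arbitrary constant and does not change $\zeta$.

\subsection{Chambers}\label{ssec:chambers}

We recall some facts on $\theta$-stable Borel subalgebras; see \cite[Ch.~VI]{Kn02}. Fix a Cartan subalgebra $\ft_\fk\subset\fb_\fk$, and take for $\ft$ its centralizer in $\g$. The $\theta$-stable Borel subalgebras containing $\ft$ correspond to the chambers cut out by the roots in the real form of $\ft_\fk$. They are permuted simply transitively by the Coxeter group $W^\theta$, whose simple reflections $s_i$ are indexed by the $\tau$-orbits in $\I$. We label the simple roots of $w\fb$ as $w\alpha_i$.

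Since we have excluded $(\fsl_{2n+1},\fso_{2n+1})$, a complex node $i$ is orthogonal to $\tau i$. Compact and complex roots restrict to roots of $\fk$, while the wall of a noncompact root is not a wall for $\fk$. The set $\Ch$ consists of the chambers inside the dominant cone of $\fk$, which is convex. This has two consequences.
\begin{itemize}
\item[(C1)] A minimal gallery between two chambers of $\Ch$ stays in $\Ch$, and all its steps are reflections at noncompact nodes.
\item[(C2)] The simple roots of $\fk$ are exactly the restrictions of the compact and complex simple roots of the chambers $\fb\in\Ch$.
\end{itemize}
We regard weights of $\ft_\fk$ as $\theta$-fixed elements of $\ft^*$. Then $\rho=\rho_\fk+\rho_\fp$. A weight $\la$ is the restriction of an integral weight of $\g$ if and only if $(\la,\alpha_i)$ lies in $d_i\Z$ for $\tau i=i$, and in $\frac12d_i\Z$ for $\tau i\ne i$. For a $\fk$-integral weight, these conditions hold at all compact and complex nodes.

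\subsection{Parabolic reduction}

Fix $\fb\in\Ch$ and a $\tau$-stable subset $S\subset\I$. Let $\g=\fu^-\oplus\fl\oplus\fu$ be the corresponding decomposition. Choose $\xi\in\ft_\fk$ with $\alpha_i(\xi)=0$ for $i\in S$ and $\alpha_i(\xi)>0$ otherwise. For $A=Y$ or $A=\B$, let $A^k$ be the eigenspaces of $\operatorname{ad}\xi$, and put
\[
A_S=A^0\Big/\sum_{k>0}A^{-k}A^k .
\]
By the triangular decomposition, $Y_S$ is identified with the subalgebra of $Y$ generated by all $h_{j,r}$ and by the $x^\pm_{i,r}$ with $i\in S$. In particular $\gr Y_S=U(\fl[z])$. Extend the projection $Y^0\to Y_S$ by zero to a map $\pi_S\colon Y\to Y_S$. Then $Y_S$ is a bialgebra with $\Delta\pi_S=(\pi_S\otimes\pi_S)\Delta$. It is a connected coalgebra, being a quotient of $Y$. The algebra $Y_\emptyset$ is a polynomial ring on the primitive elements $t_{i,r}$.

\begin{prop}\label{prop:levi}
The natural map $\B_S\to Y_S$ is injective. Its image is a left coideal subalgebra with associated graded algebra $U(\fl[z]^\theta)$.
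\end{prop}

\begin{proof}
Lift bases of $\fu^-[z]^\theta$, $\fl[z]^\theta$ and $\fu[z]^\theta$ to $\ft_\fk$-weight vectors in $\B$. The monomials in these lifts, taken in this order, form a basis of $\B$. A monomial in $\B^0$ vanishes in $\B_S$ unless all its factors are of the middle kind. The images of the remaining monomials in $Y_S$ have symbols forming a basis of $U(\fl[z]^\theta)$. The coideal property follows by applying $\pi_S\otimes\pi_S$.
\end{proof}

Thus $\B_\emptyset$ is commutative. A \emph{highest weight vector} for $\fb$ is a vector that is killed by the lifts of $\fu[z]^\theta$ for $S=\emptyset$, and on which $\B_\emptyset$ acts by a character. Each character is the highest weight of a unique irreducible module $L$. A finite-dimensional irreducible module has a highest weight for every $\fb\in\Ch$.

We write $L^S$ for the top $\xi$-eigenspace of $L$. Any nonzero vector of $L^S$ generates $L$, so it generates $L^S$ over $\B^0$. Hence $L^S$ is the irreducible $\B_S$-module with the same highest weight as $L$.

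\section{Twisted Yangians of rank one}\label{sec:rankone}

In this section $S=\{i,\tau i\}$. We show that $\B_S$ is the tensor product of a central subalgebra and a known twisted Yangian, and we deduce the shape of the highest weights. Let $\fz$ be the center of $\fl$, and put $\fl'=[\fl,\fl]$ and $\fk'=\fk\cap\fl'$. Thus $(\fl',\fk')$ is $(\fsl_2,\fsl_2)$, $(\fsl_2,\fso_2)$ or $(\fsl_2\oplus\fsl_2,\fsl_2)$, according as $i$ is compact, noncompact or complex.

\subsection{Splitting off the center}

Let $Y'\subset Y_S$ be generated by the Drinfeld generators at the nodes of $S$. By \eqref{eq:Dt} it is a subbialgebra isomorphic to $Y(\fl')$. For $j\notin S$ put
\begin{equation}\label{eq:eta}
\eta_j(u)=t_j(u)-\sum_{k\in S}A_{kj}\,t_k(u),\qquad A_{kj}=\frac{\sinh\big((\alpha_k,\alpha_j)\partial_u/2\big)}{\sinh(d_k\partial_u)} .
\end{equation}
Here $A_{kj}$ is a power series in $\partial_u^2$. By \eqref{eq:tx}, the coefficients of the $\eta_j(u)$ are central in $Y_S$. They generate a polynomial ring $Z$ with $\gr Z=U(\fz[z])$, and $Y_S=Y'\otimes Z$ as filtered algebras.

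\begin{lem}
The coefficients of $\eta_j(u)$ are primitive in $Y_S$. Hence $Y_S=Y'\otimes Z$ as bialgebras.
\end{lem}

\begin{proof}
The centralizer of the diagonal $\fl'[z]$ in $U(\fl[z])^{\otimes2}$ is $U(\fz[z])^{\otimes2}$. Indeed, pass to the symmetric algebra and bracket an invariant polynomial with $xz^N$, for $x\in\fl'$ and $N$ large. The brackets are new independent variables, so all partial derivatives along $\fl'[z]$ vanish. By induction on the degree, the centralizer of $\Delta Y'$ in $Y_S^{\otimes 2}$ is $Z\otimes Z$.

For a coefficient $\eta$, the element $\Delta\eta-\eta\otimes1-1\otimes\eta$ therefore lies in $Z\otimes Z$. The projection to $Y_\emptyset^{\otimes2}$ is injective on $Z\otimes Z$ and kills this element.
\end{proof}

\begin{lem}\label{lem:zeta}
Let $i$ be noncompact. For $y\in\fp\cap\fl'$, the map $\pi_S$ sends the element \eqref{eq:By} to an element of the same form for $Y'$, with $\zeta$ replaced by the projection of $\zeta-\frac12\rho_\fk$ to $\fk'$.
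\end{lem}

\begin{proof}
By \eqref{eq:Jh}, $\pi_SJ(\alpha_i)$ differs from the generator $J'(\alpha_i)$ of $Y'$ by $\frac14\sum(\beta,\alpha_i)\beta$, summed over the roots of $\fu$. This sum changes sign under $s_i$, so it is a multiple of $\alpha_i$. By $\fl'$-equivariance there is a scalar $a$ with $\pi_SJ(y)=J'(y)+ay$. All positive roots of $\fk$ occur in $\fu$. So $\pi_SC_\fk$ equals $C_{\fk'}+2\rho_\fk$ up to a central term.
\end{proof}

\begin{prop}\label{prop:split}
Put $\B'=\B_S\cap Y'$ and $Z^\imath=\B_S\cap Z$. Then $\B_S=\B'\otimes Z^\imath$, and $\B'$ is a twisted Yangian for $(\fl',\theta)$.
\end{prop}

\begin{proof}
The algebras $\B'$, $Z^\imath$ and $C=\B'\otimes Z^\imath$ are left coideal subalgebras. Write $\gr\B'=U(\mathfrak c)$, so that $\fk'\subset\mathfrak c\subset\fl'[z]^\theta$. We claim that $\mathfrak c$ is its own normalizer in $\fl'[z]$. If $i$ is compact or complex, this holds because $\fl'[z]$ has no $\fk'$-invariants. If $i$ is noncompact, then $\mathfrak c$ contains $(\fp\cap\fl')z$ by Lemma \ref{lem:zeta}. So $\mathfrak c=\fl'[z]^\theta$, and the claim is clear.

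Suppose that $C\neq\B_S$. Since $Y_S$ is connected, the comodule $\B_S/C$ has a nonzero coinvariant. So there is $b\in\B_S\setminus C$ with $\Delta b\in1\otimes b+Y_S\otimes C$. Let $p'\colon Y_S\to Y'$ and $p''\colon Y_S\to Z$ be the projections defined by the counits. Applying $p'\otimes p''$, or $p''\otimes p'$, to $\Delta b$ and multiplying gives back $b$. Hence
\[
b\in(Z+Y'\otimes Z^\imath)\cap(Y'+\B'\otimes Z)=Y'+Z+C .
\]
We may thus assume that $b=b'+b''$ with $b'\in Y'$ and $b''\in Z$. Then $b'\notin\B'$, since otherwise $b''\in Z^\imath$ and $b\in C$. Applying $p'\otimes p'$ gives $\Delta b'\in1\otimes b'+Y'\otimes\B'$. By Lemma \ref{lem:coinv} we may assume that the symbol of $b'$ lies in $\fl'[z]\setminus\mathfrak c$. But $b''$ is central, so $[b',\B']=[b,\B']\subset\B_S\cap Y'=\B'$. Thus the symbol of $b'$ normalizes $\mathfrak c$, a contradiction.

Hence $\B_S=C$. Passing to associated graded algebras gives $\mathfrak c=\fl'[z]^\theta$.
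\end{proof}

\subsection{The three models}\label{ssec:models}

We now identify $\B'$. Rescaling $u$, we assume in this subsection that $d_i=1$.

Let $Y^+(2)$ and $Y^-(2)$ be Olshanski's orthogonal and symplectic twisted Yangians in $Y(\mathfrak{gl}_2)$, and put $\B^\pm=Y^\pm(2)\cap Y(\fsl_2)$. These are twisted Yangians for $(\fsl_2,\fso_2)$ and $(\fsl_2,\fsl_2)$, respectively, and $Y^\pm(2)$ is the tensor product of $\B^\pm$ and its center \cite[Ch.~2]{Mol07}. On a highest weight vector of $Y(\mathfrak{gl}_2)$ of weight $(\la_{-1}(u),\la_1(u))$, the series $s_{11}(u)$ of $Y^\pm(2)$ acts by $\mu(u)=\la_1(u)\la_{-1}(-u)$. After a shift, $h(u)$ acts by $\la_{-1}(u)/\la_1(u)$. So $\B^\pm_\emptyset$ is generated by the coefficients of $h(u)/h(-u)$, and the corresponding highest weight is $\La(u)=\mu(-u)/\mu(u)$.

In this notation, Molev's results \cite{Mol98}, \cite[\S\S4.3--4.4]{Mol07} read as follows; our $\gamma$ is the negative of his.
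\begin{itemize}
\item[(M1)] The irreducible $\B^-$-module of highest weight $\La$ is finite-dimensional if and only if $\La=P(u+\frac12)/P(u-\frac12)$ with $P$ monic and even.
\item[(M2)] The irreducible $\B^+$-module of highest weight $\La$ is finite-dimensional if and only if $\La\ang{-\frac12}=\ang\gamma\,P(u+\frac12)/P(u-\frac12)$, where $P$ is monic and even and $P(\gamma+\frac12)\ne0$. It is one-dimensional if $P=1$.
\item[(M3)] The nontrivial Weyl group element preserves $\B^+$. Twisting a module by it replaces the pair $(P,\gamma)$ with $(P,-\gamma-1)$.
\end{itemize}

\subsubsection*{Compact nodes}
For $x\in\fsl_2$, choose $b(x)\in\B'$ and $b^-(x)\in\B^-$ with symbol $xz^2$. The elements of degree at most $1$ in either algebra form $U(\fsl_2)$. Hence $a=b(x)-b^-(x)$ has degree at most $1$ and satisfies $\Delta a-1\otimes a\in Y'\otimes U(\fsl_2)$. By Lemma \ref{lem:coinv}, $a\equiv J(y)$ modulo $U(\fsl_2)$ for some $y\in\fsl_2$. By equivariance, $y$ is a fixed multiple of $x$. The shifts change $b^-(x)$ by all multiples of $J(x)$ modulo $U(\fsl_2)$. Since $\fsl_2[z^2]$ is generated in degrees $0$ and $2$, the algebra $\B'$ is a shift of $\B^-$.

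\subsubsection*{Noncompact nodes}
Here $\fl'[z]^\theta$ is generated in degrees $0$ and $1$. So $\B'$ is determined, up to a shift, by the element $\zeta$ of Lemma \ref{lem:degone}. For $\B^+$ this element is zero, by (M3).

By (M2), $\B^+$ has a character $\phi_a$ with $\phi_a(\alpha_i)=a$ for every $a\in\C$. Its highest weight is $\ang{a-\frac12}/\ang{-\frac12}$. The homomorphism $\psi_a=(\id\otimes\phi_a)\Delta\colon\B^+\to Y'$ induces an automorphism of $U(\fl'[z]^\theta)$ on associated graded algebras. So it maps $\B^+$ isomorphically onto a twisted Yangian. By \eqref{eq:DB}, the latter has $(\zeta,\alpha_i)=-a$.

Lemma \ref{lem:zeta} now shows that $\B'$ is a shift of $\psi_a(\B^+)$, where $a=(\frac12\rho_\fk-\zeta,\alpha_i)$. Since $(\rho,\alpha_i)=1$, we have $a-\frac12=\kappa_i$. Pulling back along $\psi_a$ multiplies highest weights by that of $\phi_a$. Therefore (M2) and (M3) hold for the modules of $\psi_a(\B^+)$ with $\La\ang{\kappa_i}$ in place of $\La\ang{-\frac12}$. In (M3) the new pair describes the highest weight for $s_i\fb$, normalized with the constant $-a-\frac12$ that \eqref{eq:kappa} attaches to that chamber.

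\subsubsection*{Complex nodes}
Let $\iota$ be the algebra automorphism of $Y(\fsl_2)$ given by $\iota(x)=x$ and $\iota J(x)=-J(x)$. It reverses the coproduct. Hence $(\id\otimes\iota)\Delta$ embeds $Y(\fsl_2)$ in $Y'=Y(\fsl_2)^{\otimes2}$ as a twisted Yangian. By Lemma \ref{lem:degone}, $\B'$ is a shift of its image.

The two-dimensional module on which $J(x)=ax$ has highest weight $(u-a+1)/(u-a)$. These weights generate a Zariski dense subgroup of the group of all highest weights. It follows that $\iota$ acts on highest weights by $h(u)\mapsto h(-u-1)^{-1}$. So, up to a shift, the Cartan series of $\B'\cong Y(\fsl_2)$ is $h_i(u)/h_{\tau i}(-u)$, and Drinfeld's theorem applies to it.

\subsection{Highest weights}

We return to arbitrary $d_i$. In all three cases there is a constant $c_i=c_{\tau i}$ such that $\B'_\emptyset$ is generated by the coefficients of $t_i(u)-t_{\tau i}(c_i-u)$.

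\begin{thm}\label{thm:hw}
The constant $c=c_i$ depends neither on the node nor on the chamber. The algebra $\B_\emptyset$ is generated by the coefficients of the series $h_i(u)/h_{\tau i}(c-u)$, $i\in\I$.
\end{thm}

\begin{proof}
The symbols of the coefficients of all the series $t_j(u)-t_{\tau j}(c_j-u)$ span $\ft[z]^\theta$. So these coefficients generate $\B_\emptyset$.

Let $j\notin S$ be adjacent to $S=\{i,\tau i\}$. By Proposition \ref{prop:split}, $\B_\emptyset=\B'_\emptyset\otimes Z^\imath$. The projection $p'$ sends $t_j$ to $\sum_{k\in S}A_{kj}t_k$. Hence the coefficients of
\[
\sum_{k\in S}A_{kj}\big(t_k(u)-t_{\tau k}(c_j-u)\big)
\]
lie in $\B'_\emptyset$, and they have zero counit. Specialize $t_i(u)$ and $t_{\tau i}(u)$ to $f(u)=(u-c_i/2)^{-2}$. This kills the generators of $\B'_\emptyset$. The operator $\sum_{k\in S}A_{kj}$ has nonzero constant term, so we get $f(u)=f(c_j-u)$. Thus $c_j=c_i$.

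Finally, the description of the noncompact model shows that $c_i$ is the same for $\fb$ and $s_i\fb$. By (C1), $c$ does not depend on the chamber.
\end{proof}

From now on we shift $\B$ so that $c=0$. We denote by $\La_i(u)$ the eigenvalue of $h_i(u)/h_{\tau i}(-u)$ on a highest weight vector, and we put $M_i=\La_i\ang{\kappa_i}$. The highest weights are all the tuples with $\La_i(u)\La_{\tau i}(-u)=1$. The $\ft_\fk$-weight $\la$ of the highest weight vector is read from
\begin{equation}\label{eq:first}
\La_i(u)=1+2(\la,\alpha_i)u^{-1}+\cdots .
\end{equation}

Let $\D_i$ be the monoid of functions $P(u+d_i/2)/P(u-d_i/2)$, where $P$ is monic, and even if $\tau i=i$. The polynomial $P$ is determined by the function. Taking $P=u^2-(a+d_i/2)^2$ gives $\ang{a+d_i}/\ang a\in\D_i$. Since $\ang{-a}=\ang a^{-1}$, we obtain
\begin{equation}\label{eq:pair}
\ang a\ang b\in\D_i\ \text{ if }a+b\in d_i\N,\qquad\qquad \ang a\in\D_i\ \text{ if $i$ is complex and }2a\in d_i\N .
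\end{equation}

Let $i$ be noncompact and $M_i\in\D_i\ang a$. Moving the factors $u^2-(a+d_i/2)^2$ out of $P$ one at a time brings $M_i$ to the form \eqref{eq:normal}, with
\begin{equation}\label{eq:absorb}
\gamma_i\in a+d_i\N .
\end{equation}
This form is unique. Indeed, by \eqref{eq:first} two values of $\gamma_i$ differ by an element of $d_i\Z$, and if they are distinct then the smaller one violates $P(\gamma_i+d_i/2)\ne0$.

\begin{dfn}
A highest weight $\La$ is \emph{admissible} at a compact or complex node $i$ if $M_i\in\D_i$. It is admissible at a noncompact node $i$ if \eqref{eq:normal} holds. In that case its \emph{excess} at $i$ is $e_i=\gamma_i-\kappa_i$.
\end{dfn}

By \eqref{eq:first}, with $P$ as in \eqref{eq:normal},
\begin{equation}\label{eq:excess}
(\la,\alpha_i)=e_i+\tfrac12d_i\deg P,\qquad\text{so}\qquad e_i\equiv(\la,\alpha_i)\pmod{d_i\Z}.
\end{equation}
Proposition \ref{prop:split} and \S\ref{ssec:models} give the following.

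\begin{cor}\label{cor:rankone}
Let $L=L(\fb,\La)$ and $S=\{i,\tau i\}$. Then $L^S$ is finite-dimensional if and only if $\La$ is admissible at $i$.
\end{cor}

\section{Noncompact reflections}\label{sec:reflections}

In this section we prove Theorem \ref{thm:B}. We fix $\fb\in\Ch$ and a noncompact node $i$, and we put $d=d_i$. Primes now refer to the chamber $s_i\fb$. For $j\neq i$ put $n=-(\alpha_i,\alpha_j)/d$, so that $\alpha_j'=\alpha_j+n\alpha_i$. If $\tau j=j$, then the node $j$ switches between compact and noncompact exactly when $n$ is odd.

\subsection{The constants $\kappa_j$}

\begin{lem}\label{lem:kappa}
We have $\kappa_i'=-\kappa_i-d$, and $\kappa'_j=\kappa_j$ if $n=0$. For $n>0$ the following table holds; a blank entry imposes no condition.
\[
\begin{array}{c|c|l|c|c|c}
\text{case}&n&\text{type of $j$ for $\fb$, and for $s_i\fb$}&\kappa_i&\kappa_j&\kappa_j'\\\hline
\mathrm{(a)}&1&\text{complex, complex}&-d/2&0&0\\
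\mathrm{(b)}&1&\text{compact, noncompact}&&0&\kappa_i+d/2\\
\mathrm{(c)}&1&\text{noncompact, compact}&&-\kappa_i-d/2&0\\
\mathrm{(d)}&2&\text{compact, compact}&-d/2&0&0\\
\mathrm{(e)}&2&\text{noncompact, noncompact}&&-\kappa_i-d&\kappa_i\\
\mathrm{(f)}&3&\text{compact, noncompact}&-d&0&-3d/2\\
\mathrm{(g)}&3&\text{noncompact, compact}&0&-3d/2&0
\end{array}
\]
In all cases
\begin{equation}\label{eq:vacuum}
\ang{\kappa_j'}=\ang{\kappa_j}\prod_{k=1}^n\ang{\kappa_i+(k-n/2)d}.
\end{equation}
\end{lem}

\begin{proof}
Put $\tilde\kappa_j=-(\frac12\rho_\fp+\zeta,\alpha_j)$ for every node $j$. By (C2) and $\rho_\fp=\rho-\rho_\fk$, we have $\tilde\kappa_j=0$ at a compact node and $\tilde\kappa_j=-d_j/4$ at a complex node. Since $\rho_\fp'=\rho_\fp-\alpha_i$, we get $\kappa_i'=-\kappa_i-d$ and
\[
\tilde\kappa_j'=\tilde\kappa_j+n(\kappa_i+d/2).
\]
This gives the case $n=0$ and the cases (a)--(d). In the cases (e) and (g), apply (c) to the reflection at $j$. This yields $\kappa_j=-\kappa_i-nd/2$, and the displayed formula gives the other entries. Case (f) is case (g) read from $s_i\fb$ to $\fb$. Finally, \eqref{eq:vacuum} follows from the table, because $\ang a\ang{-a}=1=\ang0$.
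\end{proof}

\subsection{The reflection rule}

\begin{thm}\label{thm:reflection}
Suppose that $\La$ is admissible at $i$, with data $(P,\gamma_i)$ as in \eqref{eq:normal}. Then $L(\fb,\La)\cong L(s_i\fb,\La')$, where
\begin{equation}\label{eq:rule}
M_i'=\frac{P(u+d/2)}{P(u-d/2)}\ang{-\gamma_i-d},\qquad M_j'=M_j\prod_{k=1}^{n}\ang{\gamma_i+(k-n/2)d}\quad(j\ne i).
\end{equation}
Moreover $e_i'=-e_i$ and $\la'=\la-\frac12(\deg P)\alpha_i$. If $e_i=0$, then $\La'=\La$.
\end{thm}

\begin{proof}
Let $S=\{i\}$ and $L=L(\fb,\La)$. By Corollary \ref{cor:rankone}, $L^S$ is finite-dimensional. Its lowest weight vector is killed by the lifts of $\fu[z]^\theta$ and by the lifts of the $(-\alpha_i)$-weight space of $\fl[z]^\theta$. So it is a highest weight vector of $L$ for $s_i\fb$. The formula for $M_i'$ is (M3), transported to $\B'$ as in \S\ref{ssec:models}. Since $P$ is even, $(P,-\gamma_i-d)$ is again of the form \eqref{eq:normal}. This gives $e'_i=-e_i$, and the formula for $\la'$ follows from \eqref{eq:excess}.

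Let $j\neq i$. The coefficients of $\eta_j(u)-\eta_{\tau j}(-u)$ lie in $\B_\emptyset\cap Z=Z^\imath$, so they act on $L^S$ by scalars. The Drinfeld generators for $s_i\fb$ are obtained from those for $\fb$ by a lift of $s_i$. This lift is a product of exponentials of inner derivations of $Y_S$, so it fixes $Z$. Hence the series $\eta_j(u)$ is the same for both chambers. Evaluating on the highest and lowest weight vectors of $L^S$, we get
\[
\log\La_j'-\log\La_j=A_{ij}(\log\La_i'-\log\La_i).
\]
Let $T^a=e^{a\partial_u}$ be the shift operator, and put $F=\log\ang{\gamma_i+d/2}-\log\ang{\kappa_i+d/2}$. We have $(T^{a}+T^{-a})\log\ang b=\log\ang{b+a}+\log\ang{b-a}$. Therefore
\[
\log\La_i'-\log\La_i=\log\frac{\ang{\kappa_i}\ang{\kappa_i+d}}{\ang{\gamma_i}\ang{\gamma_i+d}}=-(T^{d/2}+T^{-d/2})F .
\]
On the other hand, \eqref{eq:eta} gives $-A_{ij}(T^{d/2}+T^{-d/2})=\sum_{k=1}^nT^{(k-(n+1)/2)d}$. It follows that
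\[
\frac{\La_j'}{\La_j}=\prod_{k=1}^n\frac{\ang{\gamma_i+(k-n/2)d}}{\ang{\kappa_i+(k-n/2)d}} .
\]
Together with \eqref{eq:vacuum}, this proves \eqref{eq:rule}. The last two displays also show that $\La'=\La$ when $\gamma_i=\kappa_i$.
\end{proof}

\section{Classification of irreducible modules}\label{sec:classification}

In this section we prove Theorem \ref{thm:A}. We restate it in terms of a notion of dominance, and then show that dominance propagates along minimal galleries.

\subsection{Dominant highest weights}

\begin{dfn}
A highest weight is \emph{dominant at the node} $j$ if it is admissible at $j$ and, when $j$ is noncompact, $e_j\succeq0$. It is \emph{dominant} if it is dominant at every node and $\la$ is $\fk$-integral.
\end{dfn}

\begin{lem}\label{lem:param}
The dominant highest weights for $\fb$ are the weights \eqref{eq:param}. The pair $(\chi,\bP)$ is determined by the weight, and $\chi$ is the class of $\la$. At a noncompact node, $e_i=0$ if and only if $\chi_i=0$ and $P_i(\kappa_i+d_i/2)\neq0$.
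\end{lem}

\begin{proof}
Let $\La$ be dominant, and let $\chi$ be the class of $\la$. By \eqref{eq:excess}, $e_i\in\chi_i+d_i\N$ at each noncompact node. So $M_i\in\D_i\ang{\kappa_i+\chi_i}$ for all $i$, which is \eqref{eq:param}. The symmetry of $\bP$ follows from $\La_i(u)\La_{\tau i}(-u)=1$.

Conversely, let $\La$ be given by \eqref{eq:param}. By \eqref{eq:first} and \S\ref{ssec:chambers}, $\la$ lies in the class $\chi$. By \eqref{eq:absorb}, $e_i\in\chi_i+d_i\N$, and $e_i=\chi_i$ exactly when $P_i(\kappa_i+\chi_i+d_i/2)\ne0$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\B$ be a twisted Yangian for $(\g,\theta)$.
\begin{enumerate}
\item If $\fb\in\Ch$ and $\La$ is dominant, then $L(\fb,\La)$ is finite-dimensional.
\item Every finite-dimensional irreducible $\B$-module has a dominant highest weight for some $\fb\in\Ch$.
\item The modules $L(\fb,\chi,\bP)$ and $L(\fb',\chi',\bP')$ are isomorphic if and only if the two triples are related by a sequence of moves \eqref{eq:move}.
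\end{enumerate}
\end{thm}

The proof is given in \S\ref{ssec:proof}.

\subsection{Propagation of dominance}

We begin with rank two.

\begin{lem}\label{lem:ranktwo}
Let $\La$ be dominant at two distinct nodes $i$ and $j$, and let $\la$ be $\fk$-integral. Reflect alternately at these nodes, ending at $i$, and suppose that every reflection is made at a noncompact node. If $i$ and $j$ are not adjacent, suppose that there is only one reflection. Then $L(\fb,\La)$ has a highest weight for the resulting chamber, and this weight is dominant at $j$.
\end{lem}

\begin{proof}
We use the following language for \eqref{eq:rule}. A reflection at $i$ \emph{sends} the numbers $\gamma_i+(k-n/2)d_i$, $1\le k\le n$, to the node $j$, and leaves the number $-\gamma_i-d_i$ at the node $i$. Two numbers at $j$ \emph{pair off} if their sum lies in $d_j\N$. By \eqref{eq:pair} they then contribute an element of $\D_j$.

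All the weights $\la$ that occur are $\fk$-integral, since they differ by roots. Suppose that $M_j\in\D_j\prod_k\ang{a_k}$ at a compact node $j$. Then $\sum_k a_k\in d_j\Z$ by \eqref{eq:first}. At a complex node we get $2\sum_ka_k\in d_j\Z$ in the same way. We use this without further comment.

\smallskip
\emph{One reflection.} Put $d=d_i$. There is nothing to prove if $n=0$, so we go through the cases of Lemma \ref{lem:kappa}.

(a) The number sent is $e_i\succeq0$. So $2e_i\in d\N$, and \eqref{eq:pair} applies.

(b) The number sent is $\kappa_j'+e_i$. So $e_j'\succeq e_i\succeq0$, by \eqref{eq:absorb}.

(c) The number sent and $\gamma_j$ have sum $e_i+e_j\succeq0$, so they pair off.

(d) The two numbers sent have sum $2e_i\succeq0$, so they pair off.

(e) The numbers sent are $\gamma_i$ and $\gamma_i+d$, and $\gamma_j+\gamma_i+d=e_i+e_j$. This sum lies in $d\N$, by \eqref{eq:excess} and because $\alpha_i+\alpha_j$ is a short compact root. Since $d_j=2d$, one of the two numbers pairs off with $\gamma_j$. The other is at least $\gamma_i$, and $\gamma_i\succeq\kappa_i=\kappa_j'$.

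(f), (g) There are two compact roots differing by $2\alpha_i$, so $2e_i\in d\N$. The numbers sent are $\gamma_i-\frac d2$, $\gamma_i+\frac d2$ and $\gamma_i+\frac{3d}2$. Their pairwise sums are three consecutive multiples of $d$, each at least $2\kappa_i\geq-2d$. Since $d_j=3d$, two of the numbers pair off. The third is at least $\kappa_i-\frac d2$. In case (f) this bound equals $\kappa_j'$. In case (g), the sum of the third number and $\gamma_j$ is at least $-2d$ and lies in $3d\Z$, so they pair off.

In the cases (b), (e) and (f), this argument and \eqref{eq:absorb} also prove:
\begin{equation}\label{eq:star}
\text{the new value of $\gamma$ at the receiving node is $\succeq$ the least number sent.}
\end{equation}

\emph{Two reflections, first at $j$ and then at $i$.} The second reflection is possible, by the case already treated. Let $\gamma_i'$ be the value at $i$ after the first one.

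Suppose that $d_i\geq d_j$. By \eqref{eq:star}, $\gamma_i'\succeq\gamma_j+d_j-d_i/2$. The second reflection makes $j$ compact and sends to it $\gamma_i'+d_i/2\succeq\gamma_j+d_j$. This pairs off with the number $-\gamma_j-d_j$ left there.

Suppose that $d_j=nd$, where $d=d_i$ and $n\in\{2,3\}$. The first reflection is of type (b), so $\gamma_i'=\gamma_j+nd/2+md$ with $m\in\N$. The second one sends to $j$ the numbers $\gamma_j+(m+k)d$, $1\leq k\leq n$. The number with $n\mid m+k$ pairs off with $-\gamma_j-nd$.

If $n=2$, the other number is at least $\gamma_j+d\succeq\kappa_j+d$. By (b) and (e), $\kappa_j+d$ is the final constant at $j$. Note that \eqref{eq:star} holds for this second reflection as well. If $n=3$, then $j$ ends up compact. The other two numbers have sum at least $2\gamma_j+3d$. By (g) and the formula $\kappa_j'=-\kappa_j-d_j$, the initial constant is $\kappa_j=-3d/2$. So the sum is at least $2e_j\succeq0$, and the two numbers pair off.

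\smallskip
\emph{More reflections.} After two reflections the node $j$ is compact, except in the case $n=2$ just treated. So the only longer sequence has three terms: long, short, long. It makes the short node compact. Since \eqref{eq:star} holds for its second reflection, the argument given for $d_i\geq d_j$ applies to its last two terms.
\end{proof}

\begin{prop}\label{prop:propagate}
Let $\La$ be dominant for $\fb$, and let $w\in W^\theta$ be such that $w\fb\in\Ch$. Then $L(\fb,\La)$ has a highest weight for $w\fb$. This weight is dominant at every node $j$ such that $w\alpha_j$ is positive for $\fb$.
\end{prop}

\begin{proof}
We use induction on the length $\ell(w)$ in $W^\theta$. Let $w\ne1$, and choose $i$ with $\ell(ws_i)<\ell(w)$. By (C1), $ws_i\fb\in\Ch$ and $i$ is noncompact for it. By induction the highest weight for $ws_i\fb$ is dominant at $i$. So Theorem \ref{thm:reflection} gives a highest weight for $w\fb$.

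Let $w\alpha_j$ be positive, that is, $\ell(ws_j)>\ell(w)$. Write $w=w_1w_2$, where $w_2\in\langle s_i,s_j\rangle$ and $w_1$ is the shortest element of its coset. Then $w_2$ is an alternating word ending in $s_i$, and it is not the longest element of $\langle s_i,s_j\rangle$. By (C1), $w_1\fb\in\Ch$ and the letters of $w_2$ are reflections at noncompact nodes. The roots $w_1\alpha_i$ and $w_1\alpha_j$ are positive. So by induction the highest weight for $w_1\fb$ is dominant at $i$ and at $j$. Now apply Lemma \ref{lem:ranktwo}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:proof}

\begin{lem}\label{lem:criterion}
Let $L=L(\fb,\La)$, with all $\La_i$ rational. Suppose that $L$ has a highest weight for every chamber in $\Ch$, and that these weights are admissible at all compact and complex nodes. Then $L$ is finite-dimensional.
\end{lem}

\begin{proof}
We can write $\La_i(u)=h_i(u)/h_{\tau i}(-u)$ with rational $h_i$. Indeed, at a complex pair take $h_i=\La_i$ and $h_{\tau i}=1$. At a fixed node $\La_i$ is a product of factors $\ang a$, and each is obtained from $h(u)=(u+a)/u$. Then $L$ is a subquotient of the $Y$-module $V(h)$. Since $\ft_\fk$ contains a regular dominant element, the $\ft_\fk$-weight spaces of $V(h)$, and hence of $L$, are finite-dimensional.

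Let $\beta$ be a simple root of $\fk$, and let $f_\beta\in\fk$ be a root vector of weight $-\beta$. By (C2), $\beta$ is the restriction of a compact or complex simple root of some chamber. By Corollary \ref{cor:rankone}, a power of $f_\beta$ kills the highest weight vector for that chamber. Since $\operatorname{ad}f_\beta$ is locally nilpotent on $Y$, the element $f_\beta$ is locally nilpotent on $L$. The positive root vectors of $\fk$ are locally nilpotent too. So the set of weights of $L$ is stable under the Weyl group $W_\fk$ of $\fk$.

For $\xi$ in the closure of any chamber of $\Ch$, the real parts of the eigenvalues of $\xi$ on $L$ are bounded above. The $W_\fk$-translates of these closed chambers cover the real form of $\ft_\fk$. So the weights of $L$ form a bounded subset of a coset of a lattice, and there are finitely many of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
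(1) A compact or complex simple root of any chamber restricts to a positive root of $\fk$, so it is positive for $\fb$. Hence Proposition \ref{prop:propagate} verifies the hypotheses of Lemma \ref{lem:criterion}.

(2) Let $L$ be finite-dimensional and irreducible. Among its weights choose $\la$ such that the value $(\la,\la)$ of the bilinear form is maximal for $\preceq$. We may take $\la$ dominant for $\fk$; its imaginary part is central in $\fk$. Then there is $\fb\in\Ch$ such that $(\la,\alpha)\succeq0$ for all positive roots $\alpha$. If $\beta$ is the restriction of a nonzero sum of positive roots, then $(\la+\beta,\la+\beta)\succ(\la,\la)$. So $\la$ is the weight of the highest weight vector for $\fb$.

This highest weight is admissible at every node, by Corollary \ref{cor:rankone}. Let $i$ be noncompact, and put $m=\frac12\deg P$, with $P$ as in \eqref{eq:normal}. If $m=0$, then $e_i=(\la,\alpha_i)\succeq0$. If $m>0$, then $\la'=\la-m\alpha_i$ is a weight of $L$, by Theorem \ref{thm:reflection}. By \eqref{eq:excess},
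\[
2me_i=(\la,\la)-(\la',\la')\succeq0 .
\]
So the highest weight is dominant.

(3) Let $\La$ be dominant for $\fb$, with $e_i=0$ at a noncompact node. By Theorem \ref{thm:reflection} and Proposition \ref{prop:propagate}, $L(\fb,\La)\cong L(s_i\fb,\La)$, and $\La$ is dominant for $s_i\fb$.

We check that the parameters $(\chi,\bP)$ of $\La$ are the same for both chambers. Let $\Sigma$ and $\Sigma'$ be the weights \eqref{eq:param} with parameters $(\chi,1)$ for $\fb$ and for $s_i\fb$. Since $\chi_i=0$, the preceding paragraph applies to $\Sigma$. So $\Sigma_j\in\D_j\Sigma'_j$ for all $j$, by Lemma \ref{lem:param}. By symmetry $\Sigma'_j\in\D_j\Sigma_j$, and hence $\Sigma=\Sigma'$. Thus the moves \eqref{eq:move} are exactly the reflections at nodes of excess zero, and they preserve the module.

Conversely, suppose that $L$ has dominant highest weights for $\fb$ and for $\fb'$. Take a minimal gallery from $\fb$ to $\fb'$. Consider one of its steps, and let $e$ be the excess at the node of reflection just before it. Proposition \ref{prop:propagate} for $\fb$ gives $e\succeq0$. Just after the step the excess at that node is $-e$, and Proposition \ref{prop:propagate} for $\fb'$ gives $-e\succeq0$. So $e=0$ at every step, and the gallery is a sequence of moves.
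\end{proof}

By Lemma \ref{lem:param}, this proves Theorem \ref{thm:A}.

\section{Consequences and examples}\label{sec:examples}

In this section we return to a fixed chamber, prove Theorem \ref{thm:C}, and make the classification explicit in some of the new cases.

\subsection{A fixed Borel subalgebra}

Given $\fb$ and $\La$, consider the following procedure. If the current weight is not admissible at some node, the procedure fails. Otherwise, if $e_i\prec0$ at some noncompact node, reflect there by \eqref{eq:rule} and repeat. If there is no such node, the procedure succeeds.

\begin{cor}\label{cor:test}
The module $L(\fb,\La)$ is finite-dimensional if and only if $\la$ is $\fk$-integral and the procedure succeeds. In that case it succeeds after at most $\frac12\dim\fp$ reflections, whatever choices are made.
\end{cor}

\begin{proof}
If $\la$ is $\fk$-integral and the procedure succeeds, it ends at a dominant weight, and Theorem \ref{thm:main}(1) applies. Conversely, let $L$ be finite-dimensional, with a dominant highest weight for $\fb^*$. The procedure cannot fail, by Corollary \ref{cor:rankone}. If $e_i\prec0$, then $\alpha_i$ is negative for $\fb^*$, by Proposition \ref{prop:propagate}. So each step lowers the number of noncompact walls that separate the current chamber from $\fb^*$.
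\end{proof}

Suppose that $\fk$ has a center. Then it is a Levi subalgebra, and some chamber $\fb$ has exactly one noncompact node. In this chamber no reflection is needed. The next statement is new in types $E_6$ and $E_7$, and has the form found in \cite{MR02,GRW17,GRW19} for the classical Hermitian pairs.

\begin{cor}
In this situation, $L(\fb,\La)$ is finite-dimensional if and only if $\La$ is admissible at every node.
\end{cor}

\begin{proof}
Necessity is Corollary \ref{cor:rankone}. For sufficiency, let $\hat\kappa_j$ be the constants \eqref{eq:kappa} defined with an arbitrary central element in place of $\zeta$. They also satisfy Lemma \ref{lem:kappa}. By \eqref{eq:vacuum} and \eqref{eq:rule}, the irreducible module $N$ with $M_j=\ang{\hat\kappa_j}$ for $\fb$ has $M_j=\ang{\hat\kappa_j}$ in every chamber. So $N$ is finite-dimensional, by Lemma \ref{lem:criterion}. At the noncompact node of $\fb$, the constant $\hat\kappa_i$ can be any complex number. Every admissible weight is therefore the weight of the top vector of $V(h)\otimes N$ for some such $N$ and some finite-dimensional $V(h)$.
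\end{proof}

\subsection{Restriction from the Yangian}

\begin{cor}\label{cor:restriction}
The module $L(\fb,\chi,\bP)$ is a composition factor of $V\otimes L(\fb,\chi,1)$ for a finite-dimensional irreducible $Y$-module $V$. It is a composition factor of some finite-dimensional $Y$-module if and only if $\chi=0$.
\end{cor}

\begin{proof}
Write $P_i(u)=\pm Q_i(u)Q_{\tau i}(-u)$ with monic $Q_i$, and let $V$ have the Drinfeld polynomials $Q_i$ relative to $\fb$. The tensor product of the two highest weight vectors has highest weight \eqref{eq:param}. For $\chi=0$, the module $L(\fb,0,1)$ is trivial. Conversely, the weights of a finite-dimensional $Y$-module are integral for $\g$.
\end{proof}

The condition $\chi=0$ means that the action of $\fk$ integrates to $K$. If $\fk$ is semisimple, then $\Ch\times\Pi$ is finite. This proves Theorem \ref{thm:C}.

\subsection{Examples}

\begin{eg}[Type CII]\label{eg:CII}
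Let $(\g,\fk)=(\fsp_{2n},\fsp_{2p}\oplus\fsp_{2n-2p})$, with $d_i=1$ for $i<n$ and $d_n=2$. Here $\Pi=0$. A chamber is a word $w\in\{\pm1\}^n$ with $p$ letters equal to $+1$. The node $i<n$ is noncompact exactly when $w_i\ne w_{i+1}$, and the node $n$ is always compact. The $i$th coordinate of $\rho_\fp$ is the number of indices $j>i$ with $w_j\ne w_i$. Hence $\kappa_i+\frac12=\pm\frac12(w_{i+2}+\dots+w_n)$ at a noncompact node.

So the finite-dimensional irreducible modules correspond to the pairs $(w,\bP)$, where $P_1,\dots,P_n$ are even monic polynomials, modulo the following relation. The letters $w_i$ and $w_{i+1}$ may be exchanged whenever
\[
P_i\big(\tfrac12(w_{i+2}+\dots+w_n)\big)\neq0 .
\]
\end{eg}

\begin{eg}[Type BDI]
Let $(\g,\fk)=(\fso_{p+q},\fso_p\oplus\fso_q)$ with $p,q\geq3$, and normalize $d_i=1$ at the long nodes. Here $\Pi=\Z/2$. The nontrivial class has $\chi_i=\frac12$ at the long noncompact nodes, and $\chi_i=0$ elsewhere.

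Consider a noncompact simple root $\varepsilon_i\pm\varepsilon_{i+1}$. Let $p'$ and $q'$ be the dimensions of the parts of $\C^p$ and $\C^q$ that are orthogonal to the weight spaces $\pm\varepsilon_1,\dots,\pm\varepsilon_{i+1}$. Then $\kappa_i+\frac12=\pm\frac14(p'-q')$. So the move at this node is allowed exactly when $\chi=0$ and $P_i(\frac14(p'-q'))\ne0$. The move at a short noncompact node is allowed exactly when $P_i(0)\ne0$.
\end{eg}

\begin{eg}[Split type $E_8$]
For $(\g,\fk)=(E_8,\fso_{16})$ there are $|W|/|W_\fk|=135$ chambers, and $\Pi=\Z/2$. The nontrivial class has $\chi_i=d_i/2$ at every noncompact node, so it admits no moves. Each iDrinfeld polynomial therefore labels exactly $135$ irreducible modules with $\chi\ne0$. It labels between $1$ and $135$ irreducible modules with $\chi=0$, and exactly one if no $P_i$ vanishes at any of the finitely many points $\kappa_i+d_i/2$.
\end{eg}

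\begin{thebibliography}{BLPW16}

\bibitem[BR17]{BR17} S.~Belliard and V.~Regelskis, \emph{Drinfeld J presentation of twisted Yangians}, SIGMA \textbf{13} (2017), Paper No.~011.

\bibitem[BLPW16]{BLPW16} T.~Braden, A.~Licata, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions II: category $\mathcal O$ and symplectic duality}, Ast\'erisque \textbf{384} (2016), 75--179.

\bibitem[CP94]{CP94} V.~Chari and A.~Pressley, \emph{A guide to quantum groups}, Cambridge University Press, 1994.

\bibitem[Dr87]{Dr87} V.~G.~Drinfeld, \emph{A new realization of Yangians and of quantum affine algebras}, Dokl. Akad. Nauk SSSR \textbf{296} (1987), 13--17.

\bibitem[GTL13]{GTL13} S.~Gautam and V.~Toledano Laredo, \emph{Yangians and quantum loop algebras}, Selecta Math. \textbf{19} (2013), 271--336.

\bibitem[GNW18]{GNW18} N.~Guay, H.~Nakajima and C.~Wendlandt, \emph{Coproduct for Yangians of affine Kac--Moody algebras}, Adv. Math. \textbf{338} (2018), 865--911.

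\bibitem[GR16]{GR16} N.~Guay and V.~Regelskis, \emph{Twisted Yangians for symmetric pairs of types B, C, D}, Math. Z. \textbf{284} (2016), 131--166.

\bibitem[GRW17]{GRW17} N.~Guay, V.~Regelskis and C.~Wendlandt, \emph{Representations of twisted Yangians of types B, C, D: I}, Selecta Math. \textbf{23} (2017), 2071--2156.

\bibitem[GRW19]{GRW19} N.~Guay, V.~Regelskis and C.~Wendlandt, \emph{Representations of twisted Yangians of types B, C, D: II}, Transform. Groups \textbf{24} (2019), 1015--1066.

\bibitem[HZ24]{HZ24} D.~Hernandez and H.~Zhang, \emph{Shifted Yangians and polynomial $R$-matrices}, Publ. Res. Inst. Math. Sci. \textbf{60} (2024), 1--69.

\bibitem[HL26]{HL26} B.~Huang and K.~Lu, \emph{Quasi-split iYangians: minimalistic presentations and coideal structures}, arXiv:2609.08269.

\bibitem[Kn02]{Kn02} A.~Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

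\bibitem[Lu22]{Lu22} K.~Lu, \emph{A note on odd reflections of super Yangian and Bethe ansatz}, Lett. Math. Phys. \textbf{112} (2022).

\bibitem[Lu26a]{Lu26a} K.~Lu, \emph{Minimalistic presentation and coideal structure of twisted Yangians}, Comm. Math. Phys. \textbf{407} (2026), Paper No.~99.

\bibitem[Lu26b]{Lu26b} K.~Lu, \emph{Classification of twisted Yangians as coideal subalgebras of Yangians}, arXiv:2610.25003.

\bibitem[LWW25]{LWW25} K.~Lu, W.~Wang and A.~Weekes, \emph{Shifted twisted Yangians and affine Grassmannian islices}, arXiv preprint, October 2025.

\bibitem[Mac02]{Mac02} N.~MacKay, \emph{Rational $K$-matrices and representations of twisted Yangians}, J. Phys. A \textbf{35} (2002), 7865--7876.

\bibitem[Mol98]{Mol98} A.~Molev, \emph{Finite-dimensional irreducible representations of twisted Yangians}, J. Math. Phys. \textbf{39} (1998), 5559--5600.

\bibitem[Mol07]{Mol07} A.~Molev, \emph{Yangians and classical Lie algebras}, Math. Surveys Monogr. \textbf{143}, Amer. Math. Soc., 2007.

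\bibitem[Mol22]{Mol22} A.~Molev, \emph{Odd reflections in the Yangian associated with $\mathfrak{gl}(m|n)$}, Lett. Math. Phys. \textbf{112} (2022).

\bibitem[MR02]{MR02} A.~Molev and E.~Ragoucy, \emph{Representations of reflection algebras}, Rev. Math. Phys. \textbf{14} (2002), 317--342.

\bibitem[Ols92]{Ols92} G.~Olshanski, \emph{Twisted Yangians and infinite-dimensional classical Lie algebras}, Quantum groups (Leningrad, 1990), Lecture Notes in Math. \textbf{1510}, Springer, 1992, 104--119.

\bibitem[SSX26]{SSX26} Y.~Shen, L.~Song and R.~Xiong, \emph{On weight modules over truncated shifted iYangians}, arXiv:2607.27596.

\bibitem[Vog79]{Vog79} D.~Vogan, \emph{The algebraic structure of the representation of semisimple Lie groups I}, Ann. of Math. \textbf{109} (1979), 1--60.

\end{thebibliography}

\end{document}
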